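# Vertex bialgebras and integrality in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Milnor–Moore theorem for vertex bialgebras whose braiding tends to the identity at infinity. We then construct such a bialgebra on the coherent cohomology of the Calabi–Yau four category obtained from any quiver with potential by adding a flat direction. This gives a BPS Lie algebra and a PBW theorem in dimension four, which to our knowledge were previously available only for $\mathbf C^4$. For the product of a threefold with a line we compute the BPS sheaves and prove that they are coherent.

## Contents

1. Introduction
2. Vertex bialgebras
3. Euler classes
4. Cohomological Hall algebras
5. The main theorem
6. Explicit computations

## 1. Introduction

**1.1.** Latyntsev [L] proved that the cohomological Hall algebra (CoHA) of a one dimensional category [KS] is compatible with Joyce's vertex coproduct [J]. For an ordinary connected cocommutative bialgebra, such a compatibility determines the structure: by the Milnor–Moore theorem, it is an enveloping algebra. We prove a theorem of this kind for vertex bialgebras and apply it in dimension four.

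**1.1.1.** Let $Q$ be a finite quiver with vertex set $I$, Euler form $\chi$ and potential $W$. Let $\delta$ be a derivation of the path algebra which kills the vertex idempotents and the cyclic class of $W$. Adjoin to the Jacobi algebra a loop $\xi$ at each vertex, subject to
$$[\xi,a]+\delta(a)=0$$
for every arrow $a$. We call $\xi$ a *flat direction*, because it can be translated by scalars.

If $(Q,W)$ describes a Calabi–Yau threefold $Y$ and $\delta=0$, the new algebra describes $Y\times\mathbf C$. Examples are $\mathbf C^4$, an ADE surface times $\mathbf C^2$, and the conifold or local $\mathbf P^2$ times $\mathbf C$. Nonzero $\delta$ gives noncommutative fourfolds which need not be products.

Write $X_d$ for the space of representations of $Q$ of dimension $d$, acted on by $G_d=\prod \mathrm{GL}_{d_i}$. We also write $W$ for the function $\operatorname{tr}W$. A module over the new algebra is a point $(B,\xi)\in X_d\times\mathfrak{gl}_d$ at which $v=[\xi,B]+\delta(B)$ and $dW$ vanish. The pair $(v,dW)$ is an isotropic section of $X_d\oplus X_d^*$, which is the local model of Donaldson–Thomas theory in dimension four [OT]. Its spinor complex is
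$$\mathcal S_d=\big(\Omega^\bullet_{X_d}\otimes\mathbf C[\mathfrak{gl}_d],\ \iota_v+dW\wedge\big).$$

Fix $\theta\in\mathbf R^I$ and put $\Lambda=\theta^\perp\cap\mathbf N^I$. A representation of dimension $d\in\Lambda$ is *semistable* if $\theta\le0$ on all its subrepresentations. **We assume throughout that $\chi$ is symmetric on $\Lambda$.** This is the usual genericity condition. It holds for all $\theta$ if $Q$ is symmetric, and for all $Q$ if $\Lambda$ spans a line. Set
$$H=\bigoplus_{d\in\Lambda}H_d,\qquad H_d=\mathrm H^\bullet(X_d^{ss}/G_d,\mathcal S_d).$$

**1.1.2.** Our main theorem is the following. The sign conventions are in 2.1.

**Theorem 5.2.1.** *The space $H$ has a Hall product and a vertex coproduct $\Delta_2(z_1,z_2)$, which form a vertex bialgebra. The subspace*
$$\mathfrak g=\{\alpha\ :\ \Delta_2\alpha=\alpha\otimes1+1\otimes\alpha+\text{terms of negative degree in }z_1,z_2\}$$
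*is closed under commutators, and the Hall product induces isomorphisms*
$$\operatorname{Sym}(\mathfrak g[z])\ \xrightarrow{\sim}\ H,\qquad U(\mathfrak g[z])\ \xrightarrow{\sim}\ \operatorname{gr}H.$$

Here $z$ acts through $\operatorname{tr}\xi$, and $H$ is filtered by the growth of its coproducts at infinity. We call $\mathfrak g$ the *BPS Lie algebra*.

**1.1.3.** When $\delta=0$ we also determine $\mathfrak g_d$ (Theorem 6.2.1). It is a finitely generated module over $\mathbf C[X_d]^{G_d}$. Formally locally, it is obtained by restricting the Hodge associated graded of an intersection complex to the graph of $-dW$. Together with Theorem 5.2.1, this is cohomological integrality for $Y\times\mathbf C$.

When the moduli space on $Y$ is projective, the graded dimension of $\mathfrak g_d$ is the refined Donaldson–Thomas invariant of $Y$ (Corollary 6.3.1).

**1.1.4.** We do not treat fourfolds without a flat direction, and 6.4.3 shows that some hypothesis is needed. Finite generation is proved only for $\delta=0$.

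**1.2. Example: loop quivers.** Take one vertex with $g$ loops, and $W=\delta=\theta=0$. Then $\mathcal S_d$ is the Koszul complex of the equations $[\xi,B_1]=\dots=[\xi,B_g]=0$. The component of $\Delta_2$ from $H_2$ to $H_1\otimes H_1$ restricts a class to diagonal matrices, divides by $(\xi_2-\xi_1)^{g-1}$, and translates $\xi_i$ by $z_i$.

For $g=2$ it therefore sends the constant function $1\in H_2$ to
$$\frac1{z_2-z_1+\xi_2-\xi_1}.$$
This class is not primitive, but it becomes primitive as the two points move apart. So it lies in $\mathfrak g$. For $g=1$ there are no poles, $\mathfrak g=\mathfrak g_1=\mathbf C[x,dx]$, and $H_d\simeq\operatorname{Sym}^d\mathbf C[x,dx,\xi]$; compare [LNY].

**1.3. A Milnor–Moore theorem.** Our main tool is Theorem 2.3.1, which is purely algebraic. The $n$-fold coproduct of an element has poles on the diagonals $z_i=z_j$. Coassociativity forces its leading term at infinity to be a polynomial, provided that "leading" is measured for all $n$ at once. These polynomials behave like the iterated coproducts of an ordinary cocommutative bialgebra, and the classical argument applies to them.

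**1.4. History.** In dimension three, integrality was proved by Efimov [E] for symmetric quivers with $W=0$, and by Davison and Meinhardt [DM] for all potentials. Dotsenko and Mozgovoy [DoM] studied Efimov's case through vertex algebras.

Jindal, Kaubrys and Latyntsev [JKL] extended the theorem of [L] to quivers with potential. They deduced integrality for $W=0$ from the Milnor–Moore theorem of Han, Li and Xiao [HLX]. That theorem needs the Hall product to be commutative and the braiding to be trivial, and Theorem 2.3.1 needs neither. Growth conditions similar to ours appear in the work of Jindal and Neguț [JN] on shuffle algebras.

In dimension four, Cao [C] recently constructed the CoHA of $\mathbf C^4$ and proved a PBW theorem for it, using a filtration by supports in $\operatorname{Sym}^d\mathbf C^4$. The idea of putting a Hall product on spinor cohomology is due to [C]. The complex used there is our $\mathcal S_d$ for three loops and $W=B_1[B_2,B_3]$.

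The strategy of section 6, which is to apply a functor to the decomposition for $W=0$, is taken from [DM].

**1.5. Summary of sections.** **Section 2** proves the Milnor–Moore theorem. **Section 3** constructs pushforwards on spinor cohomology and proves an excess intersection formula. **Section 4** defines the Hall product and computes its restriction to direct sums. **Section 5** proves the main theorem. **Section 6** computes the BPS sheaves, and is the only section that uses Hodge theory.

## 2. Vertex bialgebras

**2.1.** We work over $\mathbf C$ with $\Lambda$-graded super vector spaces. Exchanging elements $\alpha,\beta$ of dimensions $a,b\in\Lambda$ produces the sign
$$(-1)^{|\alpha||\beta|+\chi(a,b)}.$$
Commutators, symmetric algebras, enveloping algebras and tensor products of algebras are all formed with this rule. It becomes the usual Koszul rule after shifting parity by $\chi(d,d)$ and twisting products by signs [KS, §2.6]. We write $|d|=\sum d_i$.

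**2.2.** Let $H$ be a graded associative algebra with $H_0=\mathbf C$, and put $H_+=\bigoplus_{d\ne0}H_d$. Grade
$$R_n=\mathbf C[z_1,\dots,z_n,(z_i-z_j)^{-1}]$$
by total degree. Let $H^{(n)}$ be the algebra of formal sums $\sum_{k\le m}f_k$ with $f_k\in H^{\otimes n}\otimes(R_n)_k$. In this section "degree" refers only to the variables. A bar denotes the component with coefficients in $H_+^{\otimes n}$.

**2.2.1. Definition.** An *asymptotically symmetric vertex bialgebra* structure on $H$ consists of even, dimension preserving maps $\Delta_n:H\to H^{(n)}$ for $n\ge1$ and $u:H\to H$, with $\Delta_n1=1$, such that:

- **(V1)** $\Delta_1(z)=e^{z\partial}$ for a locally nilpotent operator $\partial$. For $n\geq2$, the component of $\Delta_n$ whose $i$th factor lies in $H_0$ is $\Delta_{n-1}$ in the remaining variables.

- **(V2)** Split the variables into consecutive blocks of sizes $n_1,\dots,n_k$, and write those in the $i$th block as $w_i+y_{ij}$. Then
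$$\Delta_n(w+y)=\big(\Delta_{n_1}(y_1)\otimes\dots\otimes\Delta_{n_k}(y_k)\big)\Delta_k(w).$$
On the left, inverse differences between different blocks are expanded in nonnegative powers of $y$.

- **(V3)** For $\alpha\ne0$, permuting the factors and the variables together changes $\Delta_n\alpha$ by terms of degree less than $\deg\Delta_n\alpha$.

- **(V4)** For $\alpha,\beta\neq0$, the difference $\Delta_n(\alpha\beta)-\Delta_n\alpha\cdot\Delta_n\beta$ has degree less than $\deg\Delta_n\alpha+\deg\Delta_n\beta$.

- **(V5)** $\Delta_n(u\alpha)=\sum_i\big(u^{(i)}+|d^{(i)}|z_i\big)\Delta_n\alpha$, where $u^{(i)}$ acts on the $i$th factor and $d^{(i)}$ is the dimension of that factor.

Axioms (V3) and (V4) are what remains of cocommutativity and multiplicativity when the braiding is $1+O(z^{-1})$. In the setting of [L], the role of $u$ is played by a first Chern class.

**2.3.** Define
$$F_m=\{\alpha\in H:\deg\Delta_n\alpha\le m\text{ for all }n\}.$$
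By (V1), the $\Delta_n\alpha$ for $\alpha\in H_d$, $d\neq0$, are determined by the $\overline\Delta_n\alpha$, which vanish for $n>|d|$. So the filtration is exhaustive. It is multiplicative by (V4). Also $F_{-1}=0$, since $\Delta_1\alpha$ has constant term $\alpha$.

Let $\mathfrak g\subseteq H_+$ consist of the $\alpha$ for which $\Delta_2\alpha-\alpha\otimes1-1\otimes\alpha$ has negative degree. Map $\mathfrak g[z]$ to $H$ by $\alpha z^k\mapsto(u/|d|)^k\alpha$ for $\alpha\in\mathfrak g_d$. Extend this by symmetrised multiplication to
$$\Phi:\operatorname{Sym}(\mathfrak g[z])\longrightarrow H.$$

**Theorem 2.3.1.** *Let $H$ be an asymptotically symmetric vertex bialgebra. Then $\mathfrak g$ is a Lie subalgebra of $H$. The map $\Phi$ is an isomorphism identifying $F_m$ with the elements of degree at most $m$ in $z$. Moreover $\operatorname{gr}^FH\simeq U(\mathfrak g[z])$ as algebras.*

For $\alpha\in F_m$, let the *symbol* $s_n(\alpha)$ be the degree $m$ part of $\Delta_n\alpha$. Symbols are multiplicative, and they all vanish exactly when $\alpha\in F_{m-1}$.

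**Lemma 2.3.2.** *Each $s_n(\alpha)$ is an $\mathfrak S_n$-invariant element of $H^{\otimes n}[z_1,\dots,z_n]$. Up to terms of negative degree in $y$,*
$$(\Delta_2(y_1,y_2)\otimes\mathrm{id})\,s_n(\alpha)(w)\ =\ s_{n+1}(\alpha)(w_1,w_1,w_2,\dots,w_n).\tag{1}$$

*Proof.* Invariance is (V3). By (V2),
$$\Delta_{n+1}(w_1+y_1,w_1+y_2,w_2,\dots,w_n)\alpha=(\Delta_2(y_1,y_2)\otimes\mathrm{id})\Delta_n(w)\alpha.$$
The left side shows that every term has total degree at most $m$. The right side shows that every term has degree at most $m$ in $w$.

The terms of total degree $m$ form the expansion of $s_{n+1}(\alpha)$, so this expansion has only nonnegative degrees in $y$. A pole of order $r>0$ along $z_1=z_2$ would contribute a nonzero term of degree $-r$ in $y$. Hence there is no such pole, and by symmetry there are no poles at all.

The terms of degree $m$ in $w$ form the left side of (1). They have degree at most zero in $y$, and the term of degree zero is the right side of (1). ∎

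**Lemma 2.3.3.** *If $\alpha\in\mathfrak g$, then $\alpha\in F_0$ and $s_n(\alpha)=\sum_i\alpha^{(i)}$, where $\alpha^{(i)}$ has $\alpha$ in the $i$th factor and $1$ elsewhere.*

*Proof.* Assume $\alpha\neq0$ and take $m$ minimal with $\alpha\in F_m$. For $n\ge2$, axiom (V2) gives
$$\overline\Delta_n(w+y)\alpha=(\overline\Delta_1\otimes\overline\Delta_{n-1})\overline\Delta_2(w)\alpha.$$
Every term on the right has negative degree in $w$. The expansion of the polynomial $\overline s_n(\alpha)$ has no such terms, so $\overline s_n(\alpha)=0$. By minimality of $m$ we have $s_1(\alpha)\ne0$. But (V1) and the definition of $\mathfrak g$ give $\Delta_1\alpha=\alpha$, so $m=0$. ∎

**2.3.4. Proof of Theorem 2.3.1.** For $\alpha,\beta\in\mathfrak g$, the commutator lies in $F_0$, and its symbol $s_2$ is $[\alpha,\beta]\otimes1+1\otimes[\alpha,\beta]$. So $\mathfrak g$ is a Lie subalgebra.

By (V5), $\Phi(\alpha z^k)$ lies in $F_k$ and has symbols $\sum_i\alpha^{(i)}z_i^k$. Now let $x\in\operatorname{Sym}^\ell(\mathfrak g[z])$ have degree $m$, with $\ell\geq1$. Multiplying symbols shows that $\Phi(x)\in F_m$ and that $\overline s_n(\Phi x)=0$ for $n>\ell$. It also shows that $\overline s_\ell(\Phi x)$ is the image of $x$ under the symmetrisation isomorphism
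$$\operatorname{Sym}^\ell(\mathfrak g[z])\ \xrightarrow{\sim}\ \big(\mathfrak g^{\otimes\ell}[z_1,\dots,z_\ell]\big)^{\mathfrak S_\ell}.\tag{2}$$

Given a nonzero element of $\operatorname{Sym}(\mathfrak g[z])$ of nonzero dimension, take its part of highest degree $m$, and within that its part of greatest length $\ell$. This part is detected by $\overline s_\ell$. So $\Phi$ is injective, also on associated gradeds.

Conversely let $\alpha\in H_+$ lie in $F_m$ but not in $F_{m-1}$. Take $n$ maximal with $\overline s_n(\alpha)\ne0$. Since $\overline s_{n+1}(\alpha)=0$, equation (1) and (V1) say that the first tensor factor of $\overline s_n(\alpha)$ lies in $\mathfrak g$. By symmetry all its factors do.

By (2), there is an $x$ of length $n$ and degree $m$ with $\overline s_n(\Phi x)=\overline s_n(\alpha)$. Replacing $\alpha$ by $\alpha-\Phi(x)$ lowers $n$, so after finitely many steps we reach $F_{m-1}$. Induction on $m$ proves surjectivity and the statement about $F_m$.

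Finally, the formula for the symbols of $\Phi(\alpha z^k)$ shows that $\mathfrak g[z]\to\operatorname{gr}^FH$ preserves brackets. The induced map from $U(\mathfrak g[z])$ is an isomorphism by the above and the classical PBW theorem. ∎

## 3. Euler classes

**3.1. Spinor cohomology.** Let $K$ be a parabolic subgroup, containing the diagonal torus, of a product of general linear groups. Let $X$ be a representation of $K$, with an invariant function $W$ and an invariant vector field $\delta$ such that $\delta(W)=0$. For $(x,\xi)\in X\times\mathfrak k$ put $v=\xi\cdot x+\delta(x)$. Then $v(W)=0$, so
$$\mathcal S_K(X)=\big(\Omega_X^\bullet\otimes\mathbf C[\mathfrak k],\ D=\iota_v+dW\wedge\big)$$
is a $\mathbf Z/2$-graded complex of quasicoherent sheaves on $X/K$.

Write $H_K(X)$ for its hypercohomology. There is no convergence issue, since $X/K$ has finite cohomological dimension. The space $H_K(X)$ is a module over $\mathbf C[X\times\mathfrak k]^K$ and satisfies the Künneth formula. It has pullbacks along maps of pairs $(X,K)$ that respect $W$ and $\delta$.

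Everything in this section is done with sheaves. It therefore remains valid when $X$ is replaced by an invariant open subset and each subspace by its intersection with that subset.

**3.2. Flag bundles.** Put $S_K=\mathbf C[\mathfrak k]^K$. This is the ring of polynomials on the diagonal matrices invariant under the Weyl group $\mathfrak S_K$ of the Levi factor. For a representation $N$ write $e(N)=\det(\xi|N)$.

**Lemma 3.2.1.** *If $P\subseteq K$ is parabolic, then $H_K(X)\otimes_{S_K}S_P\to H_P(X)$ is an isomorphism.*

*Proof.* The complex $\mathcal S_P(X)$ is pulled back from $\mathcal S_K(X)$ along the Grothendieck–Springer map $\pi:K\times_P\mathfrak p\to\mathfrak k$. As $S_P$ is free over $S_K$, it suffices by the projection formula to know that
$$R\pi_*\mathcal O=\mathcal O\otimes_{S_K}S_P.$$

For reductive $K$ this is standard. The source has trivial canonical bundle, so the higher direct images vanish by Grauert–Riemenschneider. The source also maps properly and birationally onto $\mathfrak k\times_{\operatorname{Spec}S_K}\operatorname{Spec}S_P$. This scheme is normal, being a complete intersection that is smooth over the regular elements.

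The general case follows by flat base change from the Levi quotient. ∎

We can thus define $\int_{K/P}:H_P(X)\to H_K(X)$ by
$$h\otimes f\ \longmapsto\ h\cdot\sum_{w\in\mathfrak S_K/\mathfrak S_P}w\Big(\frac f{e(\mathfrak k/\mathfrak p)}\Big).\tag{3}$$
The formula shows that these maps are transitive in $P$. It also shows that they commute with pullback in $X$, and with pullback along quotients of $K$ by unipotent subgroups.

**3.3. Gysin maps.** Let $i:Y\to X$ be the inclusion of a subrepresentation to which $\delta$ is tangent. Put $M=X/Y$. Choose a basis $\eta_1,\dots,\eta_c$ of $M$, viewed as odd variables, with dual linear functions $x_j$. Let $J\subseteq\Omega_X^\bullet\otimes\mathbf C[\mathfrak k]$ be the ideal generated by the $x_j$ and $dx_j$.

Since $v$ is tangent to $Y$, the operator $D$ preserves every power of $J$. So
$$T(Y,X)=\bigoplus_k\textstyle\bigwedge^kM\otimes J^k,\qquad\text{with differential } D+\sum_jx_j\eta_j,$$
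is an equivariant complex. It has two even chain maps
$$\mathcal S_K(Y)\ \xleftarrow{\ \kappa\ }\ T(Y,X)\ \xrightarrow{\ \lambda\ }\ \mathcal S_K(X).$$
The map $\lambda$ takes the summand $k=0$. The map $\kappa$ reduces the summand $k=c$ modulo the $x_j$, which leaves $\alpha\cdot\prod_j(\eta_j\,dx_j)$ for a unique form $\alpha$ on $Y$, and returns $\alpha$.

Give $x_j$ and $dx_j$ weight $1$, and $\eta_j$ weight $-1$. After choosing a complement to $Y$, the complex $T(Y,X)$ is the span of the monomials of nonnegative weight. The Koszul differential $\sum x_j\eta_j$ preserves weight. Its cohomology is spanned by the monomials containing every $\eta_j$ and no $x_j$, and such a monomial has nonnegative weight only if it contains every $dx_j$.

Filtering by $k$, we conclude that $\kappa$ is a quasi-isomorphism. Define
$$i_*=\lambda\kappa^{-1}:H_K(Y)\longrightarrow H_K(X).$$

**Lemma 3.3.1.** *The map $i_*$ is linear over $\mathbf C[X\times\mathfrak k]^K$. It commutes with external products, with change of group, with pullback along linear maps transverse to $Y$, and with $\int_{K/P}$. It is transitive for inclusions $Y\subseteq Y_1\subseteq X$.*

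*Proof.* Multiplication by functions, external products, change of group and transverse pullback all act on the complexes $T$ compatibly with $\kappa$ and $\lambda$. Compatibility with $\int_{K/P}$ then follows from (3).

For transitivity, divide the coordinates as $(x',x'')$, so that $x''$ cuts out $Y_1$, and let $(\eta',\eta'')$ be the dual basis. Let $T_1\subseteq T(Y,X)$ be spanned by the monomials whose weight in $x'',dx'',\eta''$ alone is also nonnegative. Neither $K$ nor the differential lowers this weight, so $T_1$ is an equivariant subcomplex. As above, $\kappa$ restricts to a quasi-isomorphism on $T_1$.

Setting $\eta'=0$ gives a chain map $p:T_1\to T(Y_1,X)$. Taking the coefficient of $\prod\eta''_jdx''_j$ modulo $x''$ gives a chain map $p':T_1\to T(Y,Y_1)$. Both are equivariant, and
$$\kappa p'=\kappa,\qquad\lambda p'=\kappa p,\qquad\lambda p=\lambda.$$
These identities give transitivity. ∎

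**3.4. Excess intersection.** Linearising $v$ along $Y$ gives an equivariant polynomial map $A:Y\times\mathfrak k\to\operatorname{End}M$. It is characterised by $\iota_vdx_j\equiv(Ax)_j$ modulo $(x_1,\dots,x_c)^2$.

Let $X'\subseteq X$ be the fixed subspace of a central torus of $K$, and let $i'$ be the inclusion of $Y'=Y\cap X'$ in $X'$. Split $M=M'\oplus N$ into its fixed and moving parts. Over $Y'$, the endomorphism $A$ preserves this splitting.

**Proposition 3.4.1.** *For $\alpha\in H_K(Y)$,*
$$(i_*\alpha)|_{X'}=i'_*\big(\det(A|N)\cdot\alpha|_{Y'}\big).$$

*Proof.* Restricting forms to $X'$ and setting the odd variables in $N$ to zero defines a chain map $r:T(Y,X)\to T(Y',X')$. It is compatible with $\lambda$, so it remains to compute $\kappa r\kappa^{-1}$.

Let $\overline T$ be the quotient of $T(Y,X)$ by the subcomplex $\bigoplus_k\bigwedge^kM\otimes J^{k+1}$. Both $r$ and $\kappa$ descend to these quotients, and $\kappa$ remains a quasi-isomorphism by the same weight argument. Equivariantly, $\overline T$ consists of the polynomials of weight zero in $x,dx,\eta$ with coefficients in $\mathcal S_K(Y)$. Its differential is $D_Y+\iota_{Ax}+\sum x_j\eta_j$.

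Consider the following algebraic version of the Mathai–Quillen form [MQ]:
$$\tau(A)=\det(A)\,\exp\Big(\sum_j\eta_j\,(A^{-1}dx)_j\Big).$$
Its coefficients are, up to sign, minors of $A$, so it is polynomial in $A$. It is independent of the basis. Its top component is $\prod\eta_jdx_j$ and its bottom component is $\det A$.

Applying $\iota_{Ax}$ to the exponent gives $-\sum x_j\eta_j$, so $\tau(A)$ is killed by $\iota_{Ax}+\sum x_j\eta_j$. Since $D_Y$ is linear over functions, $\alpha\mapsto\alpha\,\tau(A)$ is an equivariant chain map $\mathcal S_K(Y)\to\overline T$. It is a section of $\kappa$.

Over $Y'$ we have $\tau(A)=\tau(A|M')\,\tau(A|N)$. The map $r$ replaces the second factor by $\det(A|N)$, which proves the formula. ∎

## 4. Cohomological Hall algebras

**4.1.** We return to 1.1.1, so that $H_d=H_{G_d}(X_d^{ss})$. Let $d=d_1+\dots+d_r$ in $\Lambda$. Let $P\subseteq G_d$ and $X_P\subseteq X_d$ be the stabilisers of the corresponding standard flag. Let $i$ be the inclusion of $X_P$, and let $q$ be its projection to $\prod X_{d_k}$.

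These maps respect $W$ and $\delta$. Since every $d_k$ lies in $\Lambda$, a point of $X_P$ is semistable exactly when its graded pieces are. Define
$$m=\int_{G_d/P}\circ\ i_*\circ q^*\ :\ H_{d_1}\otimes\dots\otimes H_{d_r}\longrightarrow H_d.$$
The *Hall product* is the case $r=2$.

**Proposition 4.1.1.** *The Hall product is associative with unit $1\in H_0$. It is linear over $\mathbf C[X_d\times\mathfrak{gl}_d]^{G_d}$, which acts on the source by restriction to block diagonal matrices. It commutes with translating $\xi$ by a scalar.*

*Proof.* In either bracketing of a triple product, use 3.2 and Lemma 3.3.1 to move the second pullback before the first integration and the first Gysin map. Then move the second Gysin map before the first integration. By transitivity, the result is the map $m$ for $r=3$. The statement about the unit is clear.

A cocharacter of $P$ contracts $X_P\times\mathfrak p$ onto its block diagonal part. So every $P$-invariant function is pulled back from there, which gives linearity. Finally, scalars act trivially on $X_d$ and on $\mathfrak{gl}_d/\mathfrak p$, so translation commutes with each of the three steps. ∎

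**4.2.** Let $E,E'$ be representations of dimensions $a,b$, equipped with $\xi\in\mathfrak{gl}_a$ and $\xi'\in\mathfrak{gl}_b$. Let $e_0(a,b)$ be the determinant of $\phi\mapsto\xi'\phi-\phi\xi$ on $\bigoplus_i\operatorname{Hom}(E_i,E'_i)$. Let $e_1(a,b)$ be the determinant of the linearisation of $v$ at $E\oplus E'$ on the block
$$\bigoplus_{i\to j}\operatorname{Hom}(E_i,E'_j)\subseteq X_{a+b}.$$

Both are invariant polynomial functions, and both are multiplicative under direct sums in each argument. Put
$$\zeta(a,b)=e_1(a,b)/e_0(a,b).$$
When there are several tensor factors, the arguments indicate which two are used.

Translating $\xi$ by $z_1$ and $\xi'$ by $z_2$ turns $e_0$ and $e_1$ into monic polynomials in $z_2-z_1$. So it turns $\zeta(a,b)^{-1}$ into a series
$$(z_2-z_1)^{\chi(a,b)}\big(1+O((z_2-z_1)^{-1})\big).\tag{4}$$

**4.3.** For $c=(c_1,\dots,c_n)\in\Lambda^n$ with sum $d$, restriction to block diagonal matrices gives
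$$\operatorname{res}_c:H_d\to H_{c_1}\otimes\dots\otimes H_{c_n}.$$

**Proposition 4.3.1.** *Let $\alpha\in H_a$ and $\beta\in H_b$ with $a+b=d$. After inverting the $e_0(c_k,c_l)$ for $k\neq l$,*
$$\operatorname{res}_c(\alpha\beta)=\sum m^{\otimes n}\Big(\prod_{k\ne l}\zeta(a_k,b_l)\cdot\sigma\big(\operatorname{res}_{(a_k)}\alpha\otimes\operatorname{res}_{(b_k)}\beta\big)\Big).$$
*The sum is over decompositions $c_k=a_k+b_k$ in $\Lambda$ with $\sum a_k=a$. The map $\sigma$ interleaves the factors, using only the Koszul sign.*

*Proof.* Put $G'=\prod G_{c_k}$ and $X'=\prod X_{c_k}$. Let $\gamma=i_*q^*(\alpha\otimes\beta)\in H_P(X_d^{ss})$.

The double cosets $w\in\mathfrak S_{G'}\backslash\mathfrak S_{G_d}/\mathfrak S_P$ correspond to decompositions $c_k=a_k+b_k$ in $\mathbf N^I$ with $\sum a_k=a$. Write $P_w$ and $\gamma_w$ for the conjugates of $P$ and $\gamma$ by $w$, and put $P'_w=P_w\cap G'$. Grouping the sum (3) by double cosets gives
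$$\operatorname{res}_c\int_{G_d/P}\gamma=\sum_w\int_{G'/P'_w}\frac{\gamma_w|_{X'}}{\prod_{k\ne l}e_0(a_k,b_l)}.$$
Indeed, by Lemma 3.2.1 it suffices to check this on classes $h\otimes f$, and the denominator is the Euler class of $\mathfrak{gl}_d/(\mathfrak p_w+\operatorname{Lie}G')$.

Now apply Proposition 3.4.1 to the subspace $X_{P_w}$, the group $P'_w$, and the torus scaling the $n$ blocks. The excess space $N$ consists of the arrow maps from block $a_k$ to block $b_l$ with $k\ne l$. The function $\det(A|N)$ is $P'_w$-invariant, so it is pulled back from the associated graded. There it equals $\prod_{k\ne l}e_1(a_k,b_l)$. This gives the stated term.

Finally, on the semistable locus of $X_{P_w}\cap X'$ we have $\theta(a_k)\le0$ for all $k$, and these numbers sum to zero. So that locus is empty, and the term vanishes, unless every $a_k$ lies in $\Lambda$. ∎

## 5. The main theorem

**5.1.** Let $t_z$ translate $\xi$ by the scalar $z_k$ in the $k$th tensor factor. Translation preserves the spinor complexes, so $t_z$ maps $H^{\otimes n}$ to $H^{\otimes n}[z_1,\dots,z_n]$. Following the formula of [J, L], define
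$$\Delta_n(z)\alpha=\sum_c\ t_z\Big(\prod_{k<l}\zeta(c_k,c_l)^{-1}\cdot\operatorname{res}_c\alpha\Big),$$
with each factor $\zeta^{-1}$ expanded as in (4). This lies in $H^{(n)}$. The translation operator, which in [L] comes from $\mathrm B\mathbf G_m$, is here translation along the flat direction.

**5.2. The main theorem.**

**Theorem 5.2.1.** *The Hall product, the maps $\Delta_n$, and multiplication by $u=\operatorname{tr}\xi$ make $H$ an asymptotically symmetric vertex bialgebra. Consequently $\mathfrak g$ is a Lie subalgebra, $\Phi:\operatorname{Sym}(\mathfrak g[z])\to H$ is an isomorphism, and $\operatorname{gr}^FH\simeq U(\mathfrak g[z])$.*

*Proof.* Axioms (V1) and (V5) are immediate. Axiom (V2) follows from transitivity of restriction and multiplicativity of $\zeta$. The two expansions of each $e_1^{-1}$ occurring in it agree, because both invert the same monic polynomial in a difference of the $w_i$.

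Permutations of the blocks are realised in $G_d$, so restriction is symmetric for the Koszul sign. By (4) and the symmetry of $\chi$ on $\Lambda$,
$$t_z\,\frac{\zeta(b,a)}{\zeta(a,b)}=(-1)^{\chi(a,b)}+\text{terms of negative degree}.\tag{5}$$
This proves (V3).

For (V4), multiply the formula of Proposition 4.3.1 by $\prod_{k<l}\zeta(c_k,c_l)^{-1}$ and apply $t_z$. This is legitimate, since all the denominators become invertible series. By Proposition 4.1.1, both operations can be moved inside $m^{\otimes n}$. There $\zeta(c_k,c_l)$ becomes
$$\zeta(a_k,a_l)\,\zeta(b_k,b_l)\,\zeta(a_k,b_l)\,\zeta(b_k,a_l).$$
The first two factors are absorbed into $\Delta_n\alpha$ and $\Delta_n\beta$, and the third cancels. We obtain the braided bialgebra identity
$$\Delta_n(\alpha\beta)=m^{\otimes n}\Big(\prod_{k<l}t_z\frac{\zeta(a_l,b_k)}{\zeta(b_k,a_l)}\cdot\sigma(\Delta_n\alpha\otimes\Delta_n\beta)\Big).$$

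By (5), the leading term of the braiding is $\prod_{k<l}(-1)^{\chi(b_k,a_l)}$. Together with $\sigma$, this is the sign in the product of $H^{\otimes n}$ prescribed by 2.1. This proves (V4).

The remaining assertions follow from Theorem 2.3.1. ∎

## 6. Explicit computations

**6.1.** From now on $\delta=0$. Then $\mathcal S_d$ is $\mathbf Z$-graded, with one-forms in degree one and linear functions of $\xi$ in degree two. We raise all degrees in $H_d$ by $\chi(d,d)$. The Hall product then preserves degree, and so does $\Delta_n$ if each $z_i$ has degree two. With this shift, $\operatorname{Sym}$ has the same underlying graded space as the usual graded symmetric algebra.

Put $Z_d=X_d/\!/G_d$. The direct sum maps $Z_a\times Z_b\to Z_{a+b}$ are finite [MR]. The coproduct is linear over $\mathbf C[Z_d]$, so $\mathfrak g_d$ is a graded submodule of $H_d$. By Proposition 4.1.1,
$$H_d\simeq\operatorname{Sym}(\mathfrak g[z])_d\tag{6}$$
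is an isomorphism of graded $\mathbf C[Z_d]$-modules.

The coarse moduli space $Z_d^{ss}$ has a projective map $\rho$ to $Z_d$. Hence each graded piece of $H_d$ is finitely generated.

**6.1.1.** Fix a bound on $|d|$. Traces of finitely many cycles embed all the corresponding $Z_d$ in one vector space $V$. We include the cycles occurring in $W$. Then direct sum is addition in $V$, and $W$ is a linear function on $V$.

For a complex $\mathcal M$ of mixed Hodge modules on a smooth variety with a function $W$, let
$$\mathrm{DR}_W(\mathcal M)=\Big(\bigoplus_p\operatorname{gr}^F_p\mathrm{DR}(\mathcal M),\ \nabla+dW\wedge\Big),$$
where $F$ now denotes the Hodge filtration. This is the Koszul complex restricting $\operatorname{gr}^F\mathcal M$ from the cotangent bundle to the graph of $-dW$. For the constant sheaf it is $(\Omega^\bullet,dW\wedge)$. We ignore Tate twists.

Let $\mathrm{IC}_d$ be the intersection Hodge module of $Z_d^{ss}$ if a stable representation of dimension $d$ exists, and zero otherwise. Define
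$$\mathfrak b_d^k=\mathrm H^{k-1}\big(V,\mathrm{DR}_W(\rho_*\mathrm{IC}_d)\big).$$

**6.1.2.** We use the following known results.

**(a)** The functor $\mathrm{DR}_W$ commutes with projective pushforward. This is Laumon's formula for the associated graded of a direct image [La, S], restricted to a section of the cotangent bundle. It also commutes with external products, for the sum of the functions, and does so compatibly with the symmetric group actions of [MSS].

**(b)** Let $U_f\subseteq X_d^{ss}\times\bigoplus_i\operatorname{Hom}(\mathbf C^f,\mathbf C^{d_i})$ be the open set where the framing lies in no proper subrepresentation with dimension in $\Lambda$. Then $G_d$ acts freely on $U_f$. The quotient $Y_f$ is smooth, and is projective over $Z_d^{ss}$. In any bounded range of perverse degrees and for $f\gg0$, the direct image of $\mathbf Q_{Y_f}[-\chi(d,d)]$ agrees with the dimension $d$ part of
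$$\operatorname{Sym}\Big(\bigoplus_{a\neq0}\mathrm{IC}_a[-1]\otimes\mathbf Q[z]\Big).$$
Here $\operatorname{Sym}$ is formed using direct sum. This is the theorem of [MR], in the form of [DM, Theorem A and §4.1] for zero potential.

**(c)** For a Hodge module $\mathcal M$ on $V$, the sheaf $\operatorname{gr}^F\mathcal M$ on $T^*V$ is Cohen–Macaulay [S, 5.1.13].

**(d)** Suppose the characteristic cycle of a perverse sheaf meets the graph of $dW$ in isolated points. Then its vanishing cycles are supported at their images, with dimensions equal to the intersection multiplicities [G].

**6.2. The BPS sheaves.**

**Theorem 6.2.1.** *For all $d\neq0$ and $k$, the modules $\mathfrak g_d^k$ and $\mathfrak b_d^k$ have isomorphic completions at every closed point. In particular, $\mathfrak g_d$ is a finitely generated $\mathbf C[Z_d]$-module, and it vanishes if $Q$ has no stable representation of dimension $d$.*

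*Proof.* We first compare $H_d$ with the cohomology of $Y_f$, in three steps.

1. Multiplying $X_d^{ss}$ by the space of framings does not change $H_{G_d}$. This is because the scalars in $G_d$ act with nonzero weight on every function or form of positive polynomial degree in the framing.
2. The complement of $U_f$ has codimension tending to infinity with $f$, and the terms of the spinor complex are locally free. So restriction to $U_f$ is an isomorphism in any fixed degree, for $f\gg0$.
3. The action on $U_f$ is free. Hence $(\Omega^\bullet\otimes\mathbf C[\mathfrak{gl}_d],\iota_v)$ is a Koszul resolution of the pullback of $\Omega^\bullet_{Y_f}$, compatibly with $dW\wedge$.

Therefore, for $f\gg0$,
$$H_d^k\simeq\mathrm H^{k-\chi(d,d)}\big(Y_f,(\Omega^\bullet,dW\wedge)\big).$$
Now apply the decomposition theorem, (b) and (a). The functor $\mathrm{DR}_W\rho_*$ has bounded amplitude independent of $f$, so we obtain an isomorphism of graded $\mathbf C[V]$-modules
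$$H_d\simeq\operatorname{Sym}(\mathfrak b[z])_d.\tag{7}$$

We compare (6) and (7) by induction on $|d|$. The direct sum maps are finite. So the completion of $\operatorname{Sym}^{\ge2}(\mathfrak g[z])_d$ at a point depends, in each degree, only on the completions of the $\mathfrak g_a$ with $|a|<|d|$. By induction it is isomorphic to the corresponding completion for $\mathfrak b$.

Finitely generated modules over a complete Noetherian local ring satisfy Krull–Schmidt, so we may cancel these summands. This gives, after completion,
$$\bigoplus_{j\ge0}\mathfrak g_d^{k-2j}\simeq\bigoplus_{j\ge0}\mathfrak b_d^{k-2j}.$$
Both gradings are bounded below. Induction on $k$ and another cancellation prove the first assertion.

Only finitely many $\mathfrak b_d^k$ are nonzero, and each $\mathfrak g_d^k$ is finitely generated. The remaining assertions follow. ∎

**6.3. Donaldson–Thomas invariants.** The complex $\mathcal S_d$ is exact away from the critical locus of $W$. So $\mathfrak g_d$ is finite dimensional whenever the semistable critical locus has finite image in $Z_d$. This holds if the coarse moduli space of semistable Jacobi algebra modules of dimension $d$ is projective.

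**Corollary 6.3.1.** *If $\mathfrak g_d$ is finite dimensional, then*
$$\dim\mathfrak g_d^k=\sum_{t\in\mathbf C}\dim\mathrm H^{k-1}\big(Z_d^{ss},\varphi_{W-t}\,\mathrm{IC}_d\big),$$
*where $\varphi$ is the perverse vanishing cycle functor.*

The right side is the dimension of the BPS cohomology of [DM], summed over critical values.

*Proof.* Write $\rho_*\mathrm{IC}_d=\bigoplus_j\mathcal M_j[-j]$. By Theorem 6.2.1, each $\mathrm{DR}_W(\mathcal M_j)$ has finite dimensional cohomology. So the graph of $-dW$ meets the characteristic variety of $\mathcal M_j$ in finitely many points.

By (c), the equations of the graph form a regular sequence on $\operatorname{gr}^F\mathcal M_j$ at these points. Hence $\mathrm{DR}_W(\mathcal M_j)$ has cohomology only in degree zero, and its length is the intersection number. The characteristic cycle is conic, so the sign of $dW$ does not matter. By (d), this length is $\sum_t\dim\mathrm H^0(V,\varphi_{W-t}\mathcal M_j)$.

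Since vanishing cycles commute with $\rho_*$, the formula follows. ∎

**6.4. Examples.**

**6.4.1.** Let $Q$ be symmetric, let $\theta=0$, and suppose that the Jacobi algebra is finite dimensional. Then $\rho$ is the identity, and the last proof puts $\mathfrak g$ in degree one. So $\mathfrak g$ is abelian and $\operatorname{gr}^FH$ is an exterior algebra.

For one loop and $W=x^{n+1}$, only $\mathrm{IC}_1$ is nonzero. Thus $\mathfrak g=\mathfrak g_1=(\mathbf C[x]/x^n)\,dx$.

**6.4.2.** For the loop quivers of 1.2, the space $Z_d$ is the variety of invariants of $g$ matrices. The module $\mathfrak b_d$ is, up to shift, the cohomology of its graded intersection de Rham complex. So the invariant Koszul homology of the equations $[\xi,B_1]=\dots=[\xi,B_g]=0$, summed over all $d$, is the symmetric algebra on $\bigoplus_d\mathfrak b_d[z]$. For $g=1$ there are no simple representations of dimension $d>1$, which gives the formula in 1.2.

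**6.4.3.** Keep the quiver of 1.2, with $g\geq1$, but replace the isotropic section $(v,0)$ by zero. The spinor complex now has zero differential, and the construction of 4.1 still makes sense.

For $a,b>0$, the Gysin map raises the degree of sheaf cohomology by $gab>0$, while $q^*$ and $\int_{G_d/P}$ preserve it. Quasicoherent sheaves on $X_d/G_d$ have no higher cohomology. So the Hall product vanishes on $H_+$, and no PBW theorem of this form holds for arbitrary isotropic sections.
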